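\documentclass[11pt,oneside]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,microtype}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{booktabs}
\usepackage{parskip}
\usepackage[margin=1.05in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{fact}{Fact}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\vr}{\varrho}
\newcommand{\eps}{\varepsilon}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\hrand}{\mathfrak{h}_{\textup{rand}}}

\title{Objective Gap and Gradient Norm Convergence\\
Beyond the Silver Rate via Random Long Steps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
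\maketitle

\begin{abstract}
For $L$-smooth convex optimization, the best rate of gradient descent with a deterministic stepsize schedule is now known to be the silver rate $\Theta(1/N^{1.2715\dots})$. We show that a random schedule, drawn in advance and independently of the objective, does polynomially better. Its last iterate has expected objective gap and expected squared gradient norm $O(1/N^{1.2934\dots})$. This answers a question of Altschuler and Parrilo. We also show that stepsizes cannot replace momentum. There is an exponent $\bar\beta<2$ such that, for each $N$, a single smooth convex function leaves an objective gap of $\Omega(1/N^{\bar\beta})$ after any $N$ nonnegative steps. This lower bound covers random schedules, line searches, and all other adaptive rules.
\end{abstract}

\section{Introduction}
The only design choice in gradient descent is the length of its steps. Given an $L$-smooth convex function $f\colon\R^d\to\R$, a starting point $x_0$, and a schedule $h=(h_0,\dots,h_{N-1})$, the method computes
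\begin{equation}\label{eq:GD}
x_{n+1}=x_n-\frac{h_n}{L}\nabla f(x_n),\qquad n=0,\dots,N-1 .
\end{equation}
We ask how small the choice of $h$ can make the final objective gap $f(x_N)-f(x_\star)$ and the final squared gradient norm $\norm{\nabla f(x_N)}^2$.

Constant stepsizes give an objective gap of order $1/N$~\cite{DT}. Occasional long steps improve the constant~\cite{Grimmer} and even the exponent. With $\vr:=1+\sqrt2$, the silver stepsizes of Altschuler and Parrilo~\cite{AP1,AP2} achieve $O(1/N^{\log_2\vr})$, where $\log_2\vr=1.2715\dots$. Grimmer, Shu, and Wang~\cite{GSW} improved the constant in this bound and proved the same rate for the squared gradient norm. The composition theories of~\cite{GSWcomp,ZJ} extended these results to every $N$ and gave the best known constants, whose asymptotics were described in~\cite{LCJW}.

For deterministic schedules the exponent is now settled. Following lower bounds that include~\cite{MC,JCY,YL}, Jeong and Hong~\cite[Theorem 1.1]{JH} proved that every $h\in\R^N$ leaves a gap of $\Omega(L\norm{x_0-x_\star}^2/N^{\log_2\vr})$ on some $L$-smooth convex function. In all of these bounds the hard function depends on the schedule, so they do not apply when $h$ is random or adaptive.

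Much less is known about random schedules. Altschuler and Parrilo~\cite{APrand} showed that on \emph{separable} strongly convex functions, independent stepsizes with arcsine distributed reciprocals attain the fully accelerated asymptotic rate. They left open whether randomness helps at all without separability~\cite[Table 1]{APrand}. For general smooth convex functions, the known results therefore allowed both extremes: randomization might be useless, or it might match the $O(1/N^2)$ rate of Nesterov's method~\cite{Nes83}.

\paragraph{Our Contributions.} We rule out both extremes. Let $\alpha=0.7731\dots$ be the unique positive solution of
\begin{equation}\label{eq:alpha}
\Big(\frac1{\sqrt5}\Big)^{\alpha}+\Big(\frac{1}{4+\sqrt5}\Big)^{\alpha}
+\frac{1}{1-2^{-\alpha}}\Big(\frac{3}{5+\sqrt5}\Big)^{\alpha}=2 .
\end{equation}
Our guarantees are expressed through
\[
\beta:=1/\alpha=1.2934\dots\qquad\text{and}\qquad C_N:=\Big(\frac{N+1}{4.2}\Big)^{\beta}.
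\]
For each $N\ge4$, Section~\ref{sec:construction} constructs an explicit random schedule $\hrand^{(N)}\in[0,\infty)^N$ whose law depends only on $N$.

\begin{theorem}\label{thm:gap}
Let $f$ be $L$-smooth and convex with a minimizer $x_\star$. Then the iteration~\eqref{eq:GD} with $h=\hrand^{(N)}$ satisfies
\[
\E\,[f(x_N)-f(x_\star)]\le\frac{L\norm{x_0-x_\star}^2}{C_N}\le\frac{6.5\,L\norm{x_0-x_\star}^2}{N^{\beta}} .
\]
\end{theorem}

\begin{theorem}\label{thm:grad}
In the setting of Theorem~\ref{thm:gap},
\[
\tfrac12\,\E\norm{\nabla f(x_N)}^2\le\frac{2L(f(x_0)-f(x_\star))}{C_N}
\qquad\text{and}\qquad
\E\norm{\nabla f(x_N)}^2\le\frac{2L^2\norm{x_0-x_\star}^2}{C_N^2}.
\]
\end{theorem}

Thus, in expectation, the exponent $\log_2\vr$ in each of the three theorems of~\cite{GSW} can be replaced by $\beta$. By~\cite{JH}, no deterministic schedule attains the rate in Theorem~\ref{thm:gap}. It is natural to hope that a better distribution would reach the exponent $2$. This is false, even for a method that knows $f$ completely when it selects its steps.

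\begin{theorem}\label{thm:lower}
There are absolute constants $\bar\beta<2$ and $c>0$ with the following property. For every $N\ge1$ and $L>0$ there exist a dimension $d$, an $L$-smooth convex $f\colon\R^d\to\R$ with a minimizer $x_\star$, and a point $x_0\ne x_\star$ such that
\[
f(x_N)-f(x_\star)\ge\frac{c\,L\norm{x_0-x_\star}^2}{N^{\bar\beta}}\qquad\text{for all }h\in[0,\infty)^N\text{ simultaneously.}
\]
\end{theorem}

Since $f$ is fixed before $h$, Theorem~\ref{thm:lower} applies to every run of every rule that produces nonnegative steps, including exact line search and the Polyak and Barzilai--Borwein rules. For this class we know of no earlier bound beyond the $\Omega(1/N^2)$ bound for general first-order methods~\cite{NY,Nes18}. Table~\ref{tab:rates} summarizes the comparison.

\begin{table}[t]
\centering
\begin{tabular}{lcc}\toprule
Nonnegative stepsizes & Attainable & Lower bound\\\midrule
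Deterministic & $O(N^{-1.2715\dots})$ \cite{AP2,GSW} & $\Omega(N^{-1.2715\dots})$ \cite{JH}\\
Random, previously & $O(N^{-1.2715\dots})$ \cite{AP2,GSW} & $\Omega(N^{-2})$ \cite{NY,Nes18}\\
Random, this paper & $O(N^{-1.2934\dots})$ & $\Omega(N^{-\bar\beta})$ with $\bar\beta<2$\\\bottomrule
\end{tabular}
\caption{Worst-case (expected) objective gap after $N$ steps of gradient descent when $L=\norm{x_0-x_\star}=1$.}
\label{tab:rates}
\end{table}

\begin{remark}[On the Optimal Exponent]
Our results place the optimal exponent for random nonnegative schedules strictly between $\log_2\vr$ and $2$, but they do not determine it. We do not claim that $\beta$ is optimal, and our proof gives a value of $\bar\beta$ that is very close to $2$. We also do not know whether Theorem~\ref{thm:lower} holds for negative steps. The gain in Theorems~\ref{thm:gap} and~\ref{thm:grad} is asymptotic: at practical horizons, the bounds of~\cite{GSW,GSWcomp,ZJ} are smaller because of their better constants.
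\end{remark}

\begin{remark}[On Linear Convergence]
Suppose that $\frac12\norm{\nabla f(x)}^2\ge\mu(f(x)-f(x_\star))$ for all $x$, as is the case when $f$ is $\mu$-strongly convex. If $C_N\ge4L/\mu$, then by Theorem~\ref{thm:grad} each independent run of $\hrand^{(N)}$ halves the expected gap. Restarting as in~\cite{GSW}, the expected gap falls by a factor $\epsilon$ within $O((L/\mu)^{0.7732}\log(1/\epsilon))$ steps. Deterministic schedules require $\Omega((L/\mu)^{0.7864}\log(1/\epsilon))$ steps~\cite{JH}.
\end{remark}

\begin{remark}[On Earlier Ideas]
Our inductive inequality~\eqref{eq:P} is a version in expectation of the $s$-composability of~\cite{GSWcomp}, which parallels the primitive schedules of~\cite{ZJ}. The base cases in Section~\ref{sec:base} are known, and assembling certificates inductively is the recursive gluing of~\cite{AP1,AP2}. The new ingredient is to apply convexity between points of two trajectories, only one of which is actually run. This is reminiscent of Kobayashi's comparison of two proximal sequences~\cite{Kob}. In the lower bound, maxima of functions that reveal fresh coordinates go back to~\cite{NY}, and Moreau envelopes serve as hard instances for gradient descent in~\cite{MC,JH}. The identity~\eqref{eq:equalize} is a limiting form of the equalization property in~\cite{APrand}.
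\end{remark}

\section{Constructing the Stepsize Schedule $\hrand^{(N)}$}\label{sec:construction}

For every real $C\ge1$ we define a random schedule $\fs(C)$, the \emph{block of size $C$}. Brackets denote concatenation, and every block on a right-hand side below is sampled independently. Small blocks are deterministic:
\begin{equation}\label{eq:small}
\fs(C):=\begin{cases}[\,C-1\,]&\text{if }1\le C\le\vr,\\
[\,\fs(C/\vr),\ 1+C/\vr^2,\ \fs(C/\vr)\,]&\text{if }\vr<C<4+\sqrt5.\end{cases}
\end{equation}
The second line is the recursion that generates the silver stepsizes.

For $C\ge4+\sqrt5$, write $C=(1+1/\sqrt5)\,2^Kt$ with an integer $K\ge1$ and $t\in[7/6,7/3)$. Put
\[
u_k:=\tfrac35\,2^kt,\qquad \omega:=4+\sqrt5,\qquad T:=\frac{C}{1+\sqrt5},
\]
so that $u_K=3C/(5+\sqrt5)=3T/\sqrt5$. Define
\begin{equation}\label{eq:paths}
\begin{aligned}
\fp_0&:=\fs(t),\\
\fp_1&:=[\,\fp_0,\ 1+t/7,\ \fs(6t/7)\,],\\
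\fp_{k+2}&:=[\,\fp_k,\ 1+u_k,\ \fs(u_{k+2})\,]\qquad(0\le k\le K-2),\\
\fp_{K+1}&:=[\,\fp_{K-1},\ 1+u_{K-1},\ \fs(C/\sqrt5)\,],\\
\fp_{K+2}&:=[\,\fp_K,\ 1+3T/\omega,\ \fs(C/\omega)\,].
\end{aligned}
\end{equation}
The block $\fs(C)$ is $\fp_{K+1}$ or $\fp_{K+2}$, according to a fair coin. The coin thus selects either the chain of even indices or the chain of odd indices. Every block used in~\eqref{eq:paths} has size in $[1,C/2]$, so the recursion terminates and $\fs(C)$ takes finitely many values.

Let $\nu(C)$ be one plus the expected length of $\fs(C)$. Lemma~\ref{lem:count} in Appendix~\ref{app} shows that
\begin{equation}\label{eq:count}
\nu(C)\le2.1\,C^\alpha .
\end{equation}
For $N\ge4$ we have $C_N\ge1$ and $\nu(C_N)\le(N+1)/2$. By Markov's inequality, $\fs(C_N)$ has length at most $N$ with probability at least $1/2$. We define $\hrand^{(N)}$ to be $\fs(C_N)$ conditioned on this event and padded with zeros to length $N$.

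\subsection{Proof Strategy for Theorems~\ref{thm:gap}--\ref{thm:lower}}
Replacing $f$ by $f/L$, we take $L=1$ from now on. To a point $x$ we attach
\[
g_x:=\nabla f(x),\qquad z_x:=x-g_x,\qquad \varphi_x:=f(x)-\tfrac12\norm{g_x}^2 .
\]
In this notation, the standard inequality $f(x)\ge f(y)+\ip{g_y,x-y}+\frac12\norm{g_x-g_y}^2$ of~\cite[Theorem 2.1.5]{Nes18} takes the following form.

\begin{fact}\label{fact:Q}
If $f$ is $1$-smooth and convex, then $Q_{x,y}:=\varphi_x-\varphi_y-\ip{g_y,z_x-z_y}\ge0$ for all $x,y$.
\end{fact}

The theorems rest on two propositions.

\begin{proposition}\label{prop:block}
Let $C\ge1$, let $f$ be $1$-smooth and convex, and let $x_0$ and $v$ be arbitrary points. The last iterate $x$ of gradient descent from $x_0$ with schedule $\fs(C)$ satisfies
\begin{equation}\label{eq:P}
\E\big[\norm{z_x-z_v}^2+2C(\varphi_x-\varphi_v)+C^2\norm{g_x}^2\big]\le\norm{x_0-z_v}^2 .
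\end{equation}
\end{proposition}

For the lower bound, recall that on a quadratic with curvature $\lambda$, a step $h$ multiplies the distance to the minimizer by $|1-h\lambda|$. The second proposition gives a function that behaves almost identically, except that the factor does not vanish at $h\lambda=1$.

\begin{proposition}\label{prop:hard}
There are absolute constants $c_1,c_2>0$ such that the following holds for all sufficiently small $\eps>0$. Put
\begin{equation}\label{eq:gamma}
\ell:=\eps^{1.5},\qquad\gamma(u):=\max\{\,|1-u|-c_1\ell u,\ c_2\eps u\,\}.
\end{equation}
For all $\lambda\in(0,\eps^4]$, $N\ge1$, and $\bar h>0$, there are a $1$-smooth convex function $f$ on a finite-dimensional space, with $\min f=f(0)=0$, and a unit vector $x_0$ such that
\[
f(x_N)\ge\frac{\lambda}{5}\prod_{n=0}^{N-1}\gamma(h_n\lambda')^2
\qquad\text{for all }h\in[0,\bar h]^N\text{ and }\lambda'\in\Big[\frac{\lambda}{1+\ell},\lambda\Big].
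\]
\end{proposition}

Sections~\ref{sec:move} and~\ref{sec:block} prove Proposition~\ref{prop:block}, and Section~\ref{sec:hard} proves Proposition~\ref{prop:hard}. We first derive the theorems from them.

\begin{proof}[Proof of Theorems~\ref{thm:gap} and~\ref{thm:grad}]
Let $C=C_N$ and let $x$ be as in Proposition~\ref{prop:block}. Note that $\varphi_x-f(x_\star)=Q_{x,x_\star}\ge0$. Since $C\ge1$, taking $v=x_\star$ in~\eqref{eq:P} gives
\[
2C\,\E[f(x)-f(x_\star)]\le\norm{x_0-x_\star}^2\qquad\text{and}\qquad C^2\,\E\norm{g_x}^2\le\norm{x_0-x_\star}^2 .
\]
Taking $v=x_0$ gives
\[
C^2\,\E\norm{g_x}^2\le\norm{g_{x_0}}^2+2C(\varphi_{x_0}-f(x_\star))\le2C(f(x_0)-f(x_\star)).
\]
The random variables on the left are nonnegative, so conditioning on an event of probability at least $1/2$ at most doubles their expectations. Zero steps do not move the iterate. Finally, $4.2^\beta<6.5$.
\end{proof}

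\begin{proof}[Proof of Theorem~\ref{thm:lower}]
By Lemma~\ref{lem:integral} in Appendix~\ref{app}, we may fix $\eps$ as in Proposition~\ref{prop:hard}, together with $\sigma\in(1/2,1)$ and $c_3>0$, such that
\begin{equation}\label{eq:average}
\int_{\underline\lambda}^{\eps^4}\log\gamma(h\lambda)\,\lambda^{-1-\sigma}\,d\lambda\ge-c_3
\qquad\text{for all }h\ge0\text{ and }0<\underline\lambda<\eps^4 .
\end{equation}
Set $\bar\beta:=1/\sigma<2$.

We first deal with very large steps. Start $q(\xi):=\sum_{i=1}^{N+1}\xi_i^2/(2i)$ at $(N+1)^{-1/2}(1,\dots,1)$. Its value after $N$ steps is a positive definite quadratic form in the coefficients of the polynomial $\mu\mapsto\prod_n(1-h_n\mu)$, and one of these coefficients is $-\sum_nh_n$. Hence there is $\bar h$, depending only on $N$, such that this value is at least $1$ whenever $h\ge0$ and $\max_nh_n>\bar h$.

Let $\lambda_i:=\eps^4(1+\ell)^{-i}$, and let $m$ be the least integer with $\lambda_m\le\eps^4(2N)^{-\bar\beta}$. Then
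\[
Z:=\int_{\lambda_m}^{\lambda_0}\lambda^{-1-\sigma}\,d\lambda\ge N .
\]
Let $\pi$ be the probability measure on $[\lambda_m,\lambda_0]$ with density $\lambda^{-1-\sigma}/Z$, and let $\pi_i:=\pi([\lambda_{i+1},\lambda_i])$. Let $f_i$ be the function of Proposition~\ref{prop:hard} for $(\lambda_i,N,\bar h)$, and define
\[
f(\xi,\zeta_0,\dots,\zeta_{m-1}):=q(\xi)+\sum_{i<m}\pi_if_i(\zeta_i/\sqrt{\pi_i}).
\]
This function is $1$-smooth and convex, with minimum value $0$ at the origin. Under gradient descent on $f$, each $\zeta_i/\sqrt{\pi_i}$ follows gradient descent on $f_i$. Start these vectors at the unit vectors of the proposition and start $\xi$ as above, so that $\norm{x_0}^2=2$. If $\max_nh_n>\bar h$, then $f(x_N)\ge1$. Otherwise, Jensen's inequality and~\eqref{eq:average} give
\[
f(x_N)\ge\frac{\lambda_m}{5}\int\prod_n\gamma(h_n\lambda)^2\,d\pi(\lambda)
\ge\frac{\lambda_m}{5}\,e^{-2c_3N/Z}\ge\frac{\eps^4e^{-2c_3}}{5(1+\ell)}\,(2N)^{-\bar\beta}.\qedhere
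\]
\end{proof}

\section{A Lemma on a Long Step Followed by a Block}\label{sec:move}

In this section and the next, fix $f$ and $v$ and write $\delta_x:=\varphi_x-\varphi_v$. An \emph{$(m,B)$-move} is a step of size $1+m$, with $m\ge0$, followed by a freshly sampled block $\fs(B)$.

\begin{lemma}\label{lem:move}
Suppose that Proposition~\ref{prop:block} holds for the size $B$. Let an $(m,B)$-move take a random point $x$ to $x'$, and let $w$ be a random point. Assume that $(x,w)$ takes finitely many values and is independent of the block in the move. Then
\begin{align}
\E\big[\norm{z_{x'}-z_w}^2+2B\delta_{x'}+B^2\norm{g_{x'}}^2\big]
&\le\E\big[\norm{z_x-z_w}^2-2m\delta_x+m^2\norm{g_x}^2\big]\notag\\
&\qquad+2(m+B)\,\E\,\delta_w,\tag{$\mathrm M_w$}\\
\E\big[(B-m)(\delta_{x'}-\delta_x)+B^2\norm{g_{x'}}^2\big]&\le m^2\,\E\norm{g_x}^2.\tag{$\mathrm T$}
\end{align}
\end{lemma}
\begin{proof}
The long step lands at $z_x-mg_x$. Since $Q_{w,x}\ge0$,
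\[
\norm{z_x-mg_x-z_w}^2\le\norm{z_x-z_w}^2-2m(\delta_x-\delta_w)+m^2\norm{g_x}^2 .
\]
Condition on $(x,w)$ and apply~\eqref{eq:P} with starting point $z_x-mg_x$ and with $w$ in place of $v$. This proves $(\mathrm M_w)$.

Next let $x''$ result from a second, independent $(m,B)$-move from $x$, and add $(\mathrm M_x)$ and $(\mathrm M_{x''})$. The pairs $(x,x')$ and $(x,x'')$ have the same law. Hence $\E\norm{z_{x'}-z_x}^2$ cancels against $\E\norm{z_x-z_{x''}}^2$, and $\E\,\delta_{x''}=\E\,\delta_{x'}$. Dropping $\E\norm{z_{x'}-z_{x''}}^2\ge0$ and dividing by two gives $(\mathrm T)$.
\end{proof}

\section{Proof of Proposition~\ref{prop:block} (An Analysis of $\fs(C)$)}\label{sec:block}

We use induction along the recursion that defines $\fs(C)$. Lemma~\ref{lem:move} is therefore available for every move in~\eqref{eq:small} and~\eqref{eq:paths}. Write $R:=\norm{x_0-z_v}$.

\subsection{The Deterministic Blocks}\label{sec:base}
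Suppose that $C\le\vr$, so the block is one step $h=C-1\in[0,\sqrt2]$ from $x_0$ to $x_1$. We use the subscripts $0$ and $1$ for these points. The inequalities $Q_{v,x_0}\ge0$ and $Q_{v,x_1}\ge0$ give
\[
R^2\ge\norm{x_1-z_v}^2+2h\delta_0+(2h-h^2)\norm{g_0}^2,\qquad
\norm{x_1-z_v}^2\ge\norm{z_1-z_v}^2+2\delta_1+\norm{g_1}^2 .
\]
Since $z_0-z_1=(h-1)g_0+g_1$, we also have
\begin{multline*}
2h(\delta_0-\delta_1)+(2h-h^2)\norm{g_0}^2-(2h+h^2)\norm{g_1}^2\\
=2(1+h)Q_{x_0,x_1}+2Q_{x_1,x_0}+(2-h^2)\norm{g_0-g_1}^2\ge0 .
\end{multline*}
These three inequalities add up to~\eqref{eq:P}.

Suppose that $\vr<C<4+\sqrt5$, and put $B=C/\vr$ and $m=B/\vr$. Take~\eqref{eq:P} for the first block and add $(\mathrm M_v)+2\vr\,(\mathrm T)$ for the $(m,B)$-move that follows it. The terms at the intermediate point cancel, because $B+m=\vr(B-m)$ and $B^2=(1+2\vr)m^2$. At the last iterate, $\delta$ has coefficient $2B+2\vr(B-m)=2C$ and $\norm g^2$ has coefficient $(1+2\vr)B^2=C^2$. This is~\eqref{eq:P}.

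\subsection{The Random Blocks}
Suppose that $C\ge4+\sqrt5$. Sample all the schedules in~\eqref{eq:paths} in order of their indices, and let $w_k$ be the last iterate of $\fp_k$ started at $x_0$. Each $w_k$ with $k\ge1$ is produced by a move whose block is independent of $w_0,\dots,w_{k-1}$. We may therefore use $w=w_{k-1}$ in Lemma~\ref{lem:move}, although that point lies on the other chain.

Write $z_k,g_k,\delta_k$ for the quantities at $w_k$, and let $D_k:=\norm{z_k-z_v}^2$. For $0\le k\le K-1$, define
\begin{multline*}
V_k:=D_k+D_{k+1}+4\norm{z_k-z_{k+1}}^2\\
+5\big(u_k^2\norm{g_k}^2-2u_k\delta_k\big)+5\big(u_{k+1}^2\norm{g_{k+1}}^2+2u_{k+1}\delta_{k+1}\big).
\end{multline*}
Whenever we add inequalities below, we collect every term other than $R^2$ on the left.

\paragraph{Starting the two chains.}
Take twice~\eqref{eq:P} for $\fp_0=\fs(t)$. Add $(\mathrm M_v)+4(\mathrm M_{w_0})+\frac{24}5(\mathrm T)$ for the $(t/7,6t/7)$-move from $w_0$ to $w_1$. The distance terms sum to $D_0+D_1+4\norm{z_0-z_1}^2$, and the remaining coefficients are
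\begin{align*}
\delta_0&:\ 4t+\tfrac{10}7t-8t-\tfrac{24}7t=-10u_0,&
\norm{g_0}^2&:\ 2t^2-\tfrac{49}5\big(\tfrac t7\big)^2=5u_0^2,\\
\delta_1&:\ \tfrac{60}7t+\tfrac{24}7t=10u_1,&
\norm{g_1}^2&:\ \tfrac{49}5\big(\tfrac{6t}7\big)^2=5u_1^2 .
\end{align*}
Hence $\E V_0\le2R^2$.

\paragraph{Advancing the chains in turn.}
Let $0\le k\le K-2$. For the move from $w_k$ to $w_{k+2}$, the inequality $(\mathrm M_v)+4(\mathrm M_{w_{k+1}})$ reads
\begin{multline*}
\E\big[D_{k+2}+4\norm{z_{k+2}-z_{k+1}}^2+5\big(u_{k+2}^2\norm{g_{k+2}}^2+2u_{k+2}\delta_{k+2}\big)-8(u_k+u_{k+2})\delta_{k+1}\big]\\
\le\E\big[D_k+4\norm{z_k-z_{k+1}}^2+5\big(u_k^2\norm{g_k}^2-2u_k\delta_k\big)\big].
\end{multline*}
Since $8(u_k+u_{k+2})=20u_{k+1}$, this says exactly that $\E V_{k+1}\le\E V_k$. Hence $\E V_{K-1}\le2R^2$.

\paragraph{Ending the two chains.}
To the last bound, add $(\mathrm M_v)+4(\mathrm M_{w_K})$ for the $(u_{K-1},C/\sqrt5)$-move from $w_{K-1}$ to $w_{K+1}$. We have $5u_K^2=9T^2$ and $10u_K-8(u_{K-1}+C/\sqrt5)=(2\sqrt5-8)T$, so
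\begin{multline}\label{eq:almost}
\E\big[D_K+D_{K+1}+4\norm{z_K-z_{K+1}}^2+(2\sqrt5-8)T\delta_K+9T^2\norm{g_K}^2\\
+2\sqrt5\,C\delta_{K+1}+C^2\norm{g_{K+1}}^2\big]\le2R^2 .
\end{multline}
The move from $w_K$ to $w_{K+2}$ has $m=3T/\omega$ and $B=C/\omega$. Using $C=(1+\sqrt5)T$ and $\omega^2-5=8(2+\sqrt5)$, we find
\[
m+B=T\qquad\text{and}\qquad(\omega^2-5)(B-m)=8T/\omega .
\]
Add $(\mathrm M_v)+4(\mathrm M_{w_{K+1}})+(\omega^2-5)(\mathrm T)$ for this move to~\eqref{eq:almost}. The coefficients become
\begin{align*}
\delta_K&:\ (2\sqrt5-8)T+(30T-8T)/\omega=0,&\norm{g_K}^2&:\ 9T^2-\omega^2m^2=0,\\
\delta_{K+1}&:\ 2\sqrt5\,C-8T=2C,&\norm{g_{K+1}}^2&:\ C^2,\\
\delta_{K+2}&:\ (10C+8T)/\omega=2C,&\norm{g_{K+2}}^2&:\ \omega^2B^2=C^2 .
\end{align*}
We conclude that
\[
\sum_{k\in\{K+1,K+2\}}\E\big[D_k+2C\delta_k+C^2\norm{g_k}^2\big]+4\,\E\norm{z_{K+1}-z_{K+2}}^2\le2R^2 .
\]
The last iterate of $\fs(C)$ is $w_{K+1}$ or $w_{K+2}$ according to an independent fair coin. Dropping the last term on the left and dividing by two proves~\eqref{eq:P}.\qed

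\section{Proof of Proposition~\ref{prop:hard} (An Analysis of a Hard Function)}\label{sec:hard}

We perturb the quadratic $\frac\lambda2\norm x^2$ so that, along every trajectory, its gradient has a component of relative size about $\eps$ orthogonal to $x$. The component parallel to $x$ changes only by a relative $O(\ell)$. The orthogonal component comes from coordinates that have hardly been used before. An auxiliary vector $y$ records how much each coordinate has been used, and this keeps old coordinates from interfering.

Throughout this section,
\[
\kappa:=\eps^{0.9},\qquad W:=\eps^{1.1},\qquad\ell=\eps^{1.5},\qquad0<\lambda\le\eps^4 .
\]
The constants in $O(\cdot)$ and $\Omega(\cdot)$ are absolute, and $\eps$ is smaller than a suitable absolute constant. Subscripts on $x$ and $y$ now denote coordinates, and a superscript $+$ denotes the next iterate.

\subsection{The Function}
The variable is a pair $(x,y)$ of vectors, both indexed by $b=(j,k)$ with $0\le j\le3N+3$ and $|k|\le M$. The integer $M$ is chosen in Lemma~\ref{lem:persist}. We call $j$ the \emph{generation} of $b$. We write $x_j$ for the part of $x$ in generation $j$, and define $x_{\ge j}$ and $x_{\le j}$ similarly. Let $R_k:=(1+\ell)^k$.

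For $j\ge0$, let $A_j$ be the diagonal map that multiplies generation $i$ by $4^{\min\{i-j-2,\,0\}}$ if $i\ge j-2$, and by $0$ otherwise. The seminorms $S_j(x):=\norm{A_jx}$ are nonincreasing in $j$ and satisfy
\begin{equation}\label{eq:S}
\tfrac1{256}\norm{x_{\ge j-2}}\le S_j(x)\le\norm{x_{\ge j-2}},\qquad\quad
S_{j-1}(x)\ge4S_j(x)\ \text{ if }x_{\ge j+2}=0 .
\end{equation}
For each $b=(j,k)$ with $j\ge1$, define
\begin{align*}
P_b(x)&:=(\norm x-R_k)^2+(WR_k-S_{j-1}(x))_+^2+(S_j(x)-2WR_k)_+^2,\\
H_b(x,y)&:=-\tfrac16P_b(x)+\eps R_kx_b+\kappa R_ky_b .
\end{align*}
Let
\[
F(x,y):=\lambda\max\Big\{\tfrac14\norm x^2,\ \tfrac12\norm x^2+\max_bH_b(x,y)\Big\}.
\]
Each of the three terms of $P_b$ has the form $\min_{\xi\in X}\norm{Ax-\xi}^2$ for a closed set $X$ and a linear map with $\norm A\le1$. Subtracting such a term from $\norm x^2$ gives a supremum of convex functions. Hence $\frac12\norm x^2-\frac16P_b$ is convex, and so is $F$. Moreover, $F\ge\frac\lambda4\norm x^2$ and $F(0,0)=0$.

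Let $f$ be the Moreau envelope of $F$,
\[
f(x,y):=\min_{\tilde x,\tilde y}\ F(\tilde x,\tilde y)+\tfrac12\norm{(x,y)-(\tilde x,\tilde y)}^2 .
\]
We use the following standard properties~\cite{BC}. The function $f$ is convex and $1$-smooth. The minimizing point satisfies $\nabla f(x,y)=(x,y)-(\tilde x,\tilde y)\in\partial F(\tilde x,\tilde y)$. The norm of $\nabla f(x,y)$ is at most that of any element of $\partial F(x,y)$. From the bounds on $F$, we also have
\begin{equation}\label{eq:flower}
f(0,0)=0\qquad\text{and}\qquad f(x,y)\ge\tfrac\lambda5\norm x^2 .
\end{equation}
We start gradient descent with $y=0$ and with $x$ a unit vector in generation $0$.

\subsection{A Single Step}
For $x\ne0$, write $r:=\norm x$ and define the \emph{current generation}
\[
I:=\max\{j\ge1:\ S_{j-1}(x)\ge0.9\,Wr\}.
\]
At the starting point $I=3$. Since $S_I(x)<0.9\,Wr$, the bounds~\eqref{eq:S} give
\begin{equation}\label{eq:tail}
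\norm{x_{\ge I-2}}=O(Wr).
\end{equation}
Call $(x,y)$ \emph{regular} if $x\neq 0$ and
\begin{enumerate}
\item[(R1)] $I\ge3$, $x_{\ge I+1}=0$, and all entries of $x_{I-1}$ and $x_I$ are nonpositive;
\item[(R2)] $H_b(x,y)\ge-\ell^2r^2$ for some $b$;
\item[(R3)] $H_b(x,y)\le-P_b(x)/12$ for all $b$.
\end{enumerate}
For a stepsize $h\ge0$, put $u:=h\lambda$. We call the step \emph{small} if $u\le1/2$ and \emph{large} otherwise.

\begin{lemma}\label{lem:step}
A step from a regular point has the form
\begin{equation}\label{eq:update}
x_b^+=(1-ua_j)x_b-u\eps R_k\theta_b',\qquad y_b^+=y_b-u\kappa R_k\theta_b\qquad\text{for }b=(j,k),
\end{equation}
where $\theta$ is a probability vector and $\theta_b/2\le\theta'_b\le\theta_b$. Call $b$ \emph{active} if $\theta_b>0$. There is an absolute constant $c_0>0$ for which the following hold.
\begin{enumerate}
\item[(a)] Every active $b=(j,k)$ has $j\in\{I-1,I\}$ and $R_k=(1+O(\ell))r$.
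\item[(b)] Every $a_j$ is $1+O(\ell/W)$. There is a number $a=1+O(\ell)$ such that $a_j=a$ unless both $j\ge I-3$ and $S_{I-1}(x)\le3Wr$.
\item[(c)] $\max\{|1-u|-O(\ell u),\ \Omega(\eps u)\}\le r^+/r\le|1-u|+3\eps u$.
\item[(d)] If the step is small, then $I^+\ge I$. If it is large, then $I^+\ge I+2$, and some $i\in\{I-1,I\}$ has $\norm{x_i^+}\ge2c_0\eps ur\ge c_0\eps r^+$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $b^*$ maximize $H_b(x,y)$. By (R2) and (R3), its piece attains the maximum in $F(x,y)$, and $P_{b^*}(x)\le12\ell^2r^2$. Every $\sqrt{P_b}$ is $\sqrt3$-Lipschitz, so this piece supplies a subgradient of norm at most $2\lambda r$. Hence $(\tilde x,\tilde y)$ lies within distance $2\lambda r$ of $(x,y)$. Using $R_k\le r+\sqrt{P_b(x)}$, we obtain
\[
|H_b(\tilde x,\tilde y)-H_b(x,y)|=O(\lambda)\,(r^2+P_b(x))\qquad\text{for all }b .
\]
Recall that $\lambda\le\eps\ell^2$. By (R2) and (R3), the piece $\frac14\norm x^2$ is not maximal at $(\tilde x,\tilde y)$, and every $b$ that is maximal there has $P_b(x)=O(\ell^2r^2)$. For such $b=(j,k)$,
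\begin{equation}\label{eq:active}
R_k=(1+O(\ell))r,\qquad S_{j-1}(x)\ge Wr-O(\ell r),\qquad S_j(x)\le2Wr+O(\ell r).
\end{equation}
The second relation gives $j\le I$. By (R1) and~\eqref{eq:S} we have $S_{I-2}(x)\ge3.6\,Wr$, so the third gives $j\ge I-1$. These pieces are differentiable at $(\tilde x,\tilde y)$, and $\nabla f(x,y)$ is a convex combination of their gradients. Let $\theta$ be the vector of weights. This proves (a) and the formula for $y^+$.

For an active $b$, any term of $P_b$ involving $S_{I-2}$ or $S_I$ vanishes near $\tilde x$. Therefore the gradient of $\frac12\norm x^2-\frac16P_b$ at $\tilde x$ is
\[
(1+O(\ell))\,\tilde x+d_bA_{I-1}^2\tilde x,\qquad\text{with }d_b=O(\ell/W).
\]
By~\eqref{eq:active}, $d_b\ne0$ is possible only if $S_{I-1}(x)$ is within $O(\ell r)$ of $Wr$ or of $2Wr$. In that case
\begin{equation}\label{eq:zone}
0.95\,Wr\le S_{I-1}(x)\le3Wr .
\end{equation}
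Averaging over $b$ gives $\nabla_xf(x,y)=\lambda\big(\Lambda\tilde x+(\eps R_k\theta_b)_b\big)$, where $\Lambda$ is a scalar $1+O(\ell)$ plus $\big(\sum_b\theta_bd_b\big)A_{I-1}^2$. The map $\Lambda$ acts on generation $j$ as a scalar $\Lambda_j$. Substituting $\tilde x=x-\nabla_xf(x,y)$ yields~\eqref{eq:update} with $a_j=\Lambda_j/(1+\lambda\Lambda_j)$ and $\theta_b'=\theta_b/(1+\lambda\Lambda_j)$. This proves (b), and shows that all $a_j$ are equal unless~\eqref{eq:zone} holds.

For (c), write $x^+=(1-u)x-ue-up$, where $e_b=(a_j-1)x_b$ and $p_b=\eps R_k\theta_b'$. By (b) and~\eqref{eq:S}, $\norm e=O(\ell r)$. By (a), only $O(1)$ indices are active, so $\Omega(\eps r)\le\norm p\le2\eps r$. By~\eqref{eq:tail}, $|\ip{p,x}|=O(\eps Wr^2)=O(\ell r^2)$. Thus the component of $x^+$ along $x$ is $(1-u+O(\ell u))x$, and its orthogonal component has norm $\Omega(\eps ur)$. The upper bound in (c) follows from the triangle inequality.

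For (d), first let the step be small. Multiplying each $x_j$ by $1-ua_j>0$ leaves the ratio $S_{I-1}(x)/\norm x$ unchanged unless~\eqref{eq:zone} holds, and then changes it by a factor $1+O(\ell/W)$. In both cases the ratio remains at least $0.9\,W$. By (R1), subtracting $up$ afterwards can only increase the norms of generations $I-1$ and $I$. Their squares have positive coefficients in $S_{I-1}(x)^2-(0.9\,W)^2\norm x^2$. Hence $I^+\ge I$.

Now let the step be large. Some $i\in\{I-1,I\}$ has $\norm{p_i}=\Omega(\eps r)$. By~\eqref{eq:tail}, for a suitable $c_0$,
\[
\norm{x_i^+}\ge u\norm{p_i}-O(uWr)\ge2c_0\eps ur .
\]
By (c), $r^+\le2ur$. Thus $S_{i+2}(x^+)\ge c_0\eps r^+/256>Wr^+$, which gives $I^+\ge i+3\ge I+2$.
\end{proof}

\subsection{All Iterates Are Regular}

\begin{lemma}\label{lem:persist}
If $M$ is large enough in terms of $\eps$, $N$, and $\bar h$, then for every $h\in[0,\bar h]^N$ all iterates are regular.
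\end{lemma}
\begin{proof}
We argue by induction. Consider an iterate $(x,y)$ whose predecessors are all regular, so that Lemma~\ref{lem:step} describes every step taken so far. By part (c), $r$ lies in a compact subinterval of $(0,\infty)$ that depends only on $\eps$, $N$, and $\bar h$. Choose $M$ so that $[R_{-M},R_M]$ contains this interval. Let $s_b$ be the sum of $u\theta_b$ over the steps taken so far, so that $y_b=-\kappa R_ks_b$.

\emph{Proof of (R1).} A coordinate outside generation $0$ is zero until its index has been active. By parts (a) and (d), we therefore have $I\ge3$ and $x_{\ge I+1}=0$. In particular $I$ grows by at most $3$ in each step, so $I\le3N+3$.

Call a generation \emph{old} if it contained an active index at or before the most recent large step. If there has been no large step, no generation is old. By (a) and (d), every old generation has $j\le I-2$. If $j\ge1$ is not old, then $x_j$ has been changed only by small steps, and in a small step $0\le1-ua_j\le1$. So~\eqref{eq:update} gives
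\begin{equation}\label{eq:young}
-\eps R_ks_b\le x_b\le0\qquad\text{if $b=(j,k)$ and $j\ge1$ is not old.}
\end{equation}
This proves (R1).

\emph{Proof of (R2).} Choose $k$ with $R_k\le r<(1+\ell)R_k$. Take $j=I$ if $S_{I-1}(x)\ge Wr$, and $j=I-1$ otherwise. Since $S_{I-2}(x)\ge3.6\,Wr$ and $S_I(x)<0.9\,Wr$, the last two terms of $P_b(x)$ vanish for $b=(j,k)$. Hence $P_b(x)\le\ell^2r^2$.

If $b$ has ever been active, then $\norm x$ was $(1+O(\ell))R_k$ when this first happened. That step and all later ones were small, because $j$ is not old. By (c), each of them multiplied $\norm x$ by at most $1-u/2$. Since $r\ge R_k$, their values of $u$ sum to $O(\ell)$. So in all cases $s_b=O(\ell)$, and~\eqref{eq:young} gives
\[
H_b(x,y)\ge-\ell^2r^2/6-O\big((\eps^2+\kappa^2)\ell r^2\big)\ge-\ell^2r^2,
\]
where we used $\kappa^2=\eps^{0.3}\ell$.

\emph{Proof of (R3).} Fix $b=(j,k)$ with $j\ge1$, and abbreviate $P:=P_b(x)$ and $S_j:=S_j(x)$. We must show that
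\begin{equation}\label{eq:goal}
\eps R_kx_b\le P/12+\kappa^2R_k^2s_b .
\end{equation}
We may assume that $x_b>0$, so $j$ is old by~\eqref{eq:young}. The definition of $P$ gives
\begin{equation}\label{eq:Pbounds}
S_j\le\sqrt P+2WR_k\qquad\text{and}\qquad R_k\le r+\sqrt P .
\end{equation}
Since $x_b\le16S_j$, the first bound yields $\eps R_kx_b\le P/12+O(\eps^2R_k^2)$. If $s_b\ge\eps^{0.1}$, then $\kappa^2s_b\ge\eps^{1.9}$, and~\eqref{eq:goal} follows. So assume that $s_b<\eps^{0.1}$. We will show that
\begin{equation}\label{eq:claims}
S_j=\Omega(\eps r)\qquad\text{and}\qquad x_b=O(\eps^{0.1}S_j).
\end{equation}
Since $W=\eps^{1.1}$, the first of these estimates and~\eqref{eq:Pbounds} give $S_j\le2\sqrt P$ and $\eps R_k=O(\sqrt P)$. The second then gives $\eps R_kx_b=O(\eps^{0.1}P)$, which proves~\eqref{eq:goal}.

Call a part of $x$ \emph{settled} from some iterate on if each subsequent step, up to the present iterate, simply multiplies it by that step's factor $1-ua$. Ratios between settled parts do not change. We need two observations.
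\begin{enumerate}
\item[(i)] At every iterate, $x_{\le I-4}$ is settled from then on. This follows from (a), (b), and the monotonicity of $I$.
\item[(ii)] If $\norm{x_i}\ge c_0\eps\norm x$ at some iterate, then from then on $x_{\le i}$ is settled and $\norm{x_{\ge i}}\ge c_0\eps\norm x$.
\end{enumerate}
To see (ii), note that $\norm{x_{\ge i}}\ge c_0\eps\norm x$ implies $S_{i+2}(x)>3W\norm x$. So either $I\ge i+4$, or $I=i+3$ and $S_{I-1}(x)>3W\norm x$. By (a) and (b), the next step multiplies $x_{\le i}$ by $1-ua$. This preserves the inequality $\norm{x_i}\ge c_0\eps\norm{x_{\le i}}$, which in turn implies $\norm{x_{\ge i}}\ge c_0\eps\norm x$ at the next iterate.

Apply (ii) to the generation $i$ that (d) provides for the most recent large step. Since $j$ is old, $j\le i+1$. Hence $S_j\ge\norm{x_{\ge i}}/256=\Omega(\eps r)$, which is the first estimate in~\eqref{eq:claims}.

For the second, consider the last step in which $b$ was active or $a_j\ne a$. Let $r'$, $I'$, and $u$ refer to this step. The coordinate $x_b$ is settled after it and is nonzero now, so $j\le I'$. Before the step, $|x_b|=O(Wr')$. This follows from (a) and~\eqref{eq:tail} if $b$ was active, and from (b) and~\eqref{eq:S} otherwise. Since $u\theta_b\le s_b<\eps^{0.1}$, the update~\eqref{eq:update} shows that right after the step
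\[
|x_b|=O\big(\eps^{1.1}(1+u)r'\big).
\]
Suppose that the step was large. By (d) and (ii), it left a settled generation $i\ge I'-1\ge j-1$ of norm $\Omega(\eps ur')$. At the present iterate we therefore have $x_b=O(\eps^{0.1}\norm{x_i})=O(\eps^{0.1}S_j)$.

Suppose that the step was small. By~\eqref{eq:tail}, one of $x_{\le I'-4}$ and $x_{I'-3}$ had norm at least $r'/2$ before the step. By (i) or (ii) this part is settled from then on, and right after the step its norm was at least $r'/6$. At the present iterate we therefore have $x_b=O(\eps^{1.1}r)=O(\eps^{0.1}S_j)$. This proves~\eqref{eq:claims} and completes the induction.
\end{proof}

We can now finish the proof of Proposition~\ref{prop:hard}. By Lemma~\ref{lem:persist}, the lower bound in Lemma~\ref{lem:step}(c) holds at every step. If $\lambda'\in[\lambda/(1+\ell),\lambda]$, then $u'=h\lambda'$ satisfies $u'\le u\le(1+\ell)u'$. Hence $r^+\ge\gamma(h\lambda')\,r$ for suitable absolute constants $c_1$ and $c_2$. Multiplying these bounds over the $N$ steps and applying~\eqref{eq:flower} proves the proposition.\qed

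\appendix
\section{Useful Estimates}\label{app}

The left side of~\eqref{eq:alpha} is strictly decreasing in $\alpha>0$. It is approximately $2.0001$ at $0.7731$ and $1.9998$ at $0.7732$, which locates $\alpha$.

\begin{lemma}\label{lem:count}
For all $C\ge1$, we have $\nu(C)\le2.1\,C^\alpha$.
\end{lemma}
\begin{proof}
On the intervals $[1,\vr]$, $(\vr,\vr^2]$, and $(\vr^2,4+\sqrt5)$, the function $\nu$ equals $2$, $4$, and $8$ respectively. The claim holds there because $\vr^\alpha>1.97$.

Let $C\ge4+\sqrt5$, and assume the claim for the blocks in~\eqref{eq:paths}. An $(m,B)$-move has expected length $\nu(B)$, and each move in~\eqref{eq:paths} belongs to exactly one of $\fp_{K+1}$ and $\fp_{K+2}$. Hence
\[
\nu(C)=\nu(t)+\frac12\Big[\nu(6t/7)+\sum_{k=2}^K\nu(u_k)+\nu(C/\sqrt5)+\nu(C/\omega)\Big].
\]
Since $t<\vr$, we have $\nu(t)=\nu(6t/7)=2$. Also $\sum_{k=2}^Ku_k^\alpha=(u_K^\alpha-u_1^\alpha)/(1-2^{-\alpha})$ and $u_K=3C/(5+\sqrt5)$. The induction hypothesis and~\eqref{eq:alpha} now give
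\[
\nu(C)\le2.1\,C^\alpha+3-\frac{1.05\,u_1^\alpha}{1-2^{-\alpha}} .
\]
Since $u_1\ge7/5$, the last fraction is at least $1.05\cdot1.29/0.42>3$.
\end{proof}

\begin{lemma}\label{lem:integral}
Let $\gamma$ be given by~\eqref{eq:gamma}. For every sufficiently small $\eps>0$, there are $\sigma\in(1/2,1)$ and $c_3>0$ such that~\eqref{eq:average} holds.
\end{lemma}
\begin{proof}
The integral $J(\sigma):=\int_0^\infty\log\gamma(u)\,u^{-1-\sigma}du$ converges absolutely and is continuous in $\sigma\in(0,1)$. We first show that $J(1/2)>0$. The substitution $u=s^{-2}$ gives
\begin{equation}\label{eq:equalize}
\int_0^\infty\frac{\log|1-u|}{u^{3/2}}\,du
=2\lim_{s\to\infty}\big[(s+1)\log(s+1)+(s-1)\log(s-1)-2s\log s\big]=0 .
\end{equation}
Thus $J(1/2)=\int_0^\infty\log\big(\gamma(u)/|1-u|\big)\,u^{-3/2}du$. On the interval $|1-u|\le c_2\eps/4$ we have $\gamma(u)\ge2|1-u|$, so this interval contributes $\Omega(\eps)$. Outside it, $\ell u/|1-u|=O(\eps^{1/2})$, and so
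\[
\log\big(\gamma(u)/|1-u|\big)\ge-2c_1\ell u/|1-u| .
\]
The rest of the integral is therefore at least $-O(\ell\log(1/\eps))$. Since $\ell=\eps^{1.5}$, we get $J(1/2)>0$ for small $\eps$. By continuity, we may fix $\sigma\in(1/2,1)$ with $J(\sigma)>0$.

Let $G(s):=\int_0^s\log\gamma(u)\,u^{-1-\sigma}du$. This function is bounded, and it is positive for all $s$ beyond some $s_0$. Since $\gamma$ is convex and $\gamma(0)=1$, the integrand is nonpositive up to some point and nonnegative afterwards. Hence $G(s)-G(s')\ge\min\{0,G(s)\}$ whenever $0\le s'\le s$. The integral in~\eqref{eq:average} equals
\[
h^\sigma\big(G(h\eps^4)-G(h\underline\lambda)\big)\ge h^\sigma\min\{0,G(h\eps^4)\}\ge-(s_0/\eps^4)^\sigma\sup|G| ,
\]
which proves the lemma.
\end{proof}

\end{document}
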